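# Integrable turbulence is the nonlinear stage of modulational instability for almost every localized perturbation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The focusing nonlinear Schrödinger equation is considered on the line with a nonzero background. Perturbations with sufficiently fast exponential decay are known to produce a wedge of modulated elliptic waves between two plane waves, which is widely regarded as the universal outcome of localized modulational instability. It is shown here that this outcome is exceptional. After an arbitrarily small random Schwartz function of subexponential size is added to any smooth localized perturbation, the solution almost surely approaches, at large scales, a homogeneous state with mean intensity equal to that of the background, kurtosis exactly 2, and the spectral characteristics of the bound-state soliton gas. These features of integrable turbulence had been found numerically for spatially stationary noise. No smallness or spectral assumption is made, and the threshold between exponential and subexponential decay is sharp.

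## 1. Introduction

This paper determines the large-scale behavior of typical solutions of the initial value problem (IVP) for the focusing nonlinear Schrödinger (NLS) equation
$$
iq_t+q_{xx}+2(|q|^2-1)q=0,\qquad q(x,0)=f(x),\qquad \lim_{x\to\pm\infty}q(x,t)=q_\pm, \tag{1.1}
$$
where $|q_\pm|=1$. Other background amplitudes reduce to this one by scaling. The equation has the Lax pair
$$
\Psi_x=X\Psi,\qquad \Psi_t=Y\Psi, \tag{1.2}
$$
$$
X=ik\sigma_3+Q,\qquad Y=-2ik^2\sigma_3+i\sigma_3(Q_x-Q^2-I)-2kQ,\qquad Q=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix},
$$
with $\sigma_j$ denoting the Pauli matrices.

The constant background is unstable to long waves. What happens once the disturbance has become large is known as *the nonlinear stage of modulational instability*, and the literature offers two very different descriptions of it.

The first concerns localized perturbations. Using the inverse scattering transform of [4], Biondini and Mantzavinos [7, 8] showed that the solution tends to plane waves for $|x|>4\sqrt2\,t$ and to a modulated elliptic wave in the wedge $|x|<4\sqrt2\,t$. Biondini, Li and Mantzavinos [5] showed that this structure survives in the presence of a soliton, under the hypothesis
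$$
e^{|x|}(f-q_\pm)\in L^1(\mathbb R_\pm). \tag{1.3}
$$
Painlevé asymptotics for the same problem were recently obtained in [23]. The wedge has been seen in other models [6] and in optical fibers [19], and it is usually described as the universal response to a generic localized perturbation. Hypothesis (1.3) enters these proofs through the analytic continuation of the reflection coefficient. The decay rate is also known to affect the creation of breathers [11].

The second description concerns spatially stationary noise. Agafontsev and Zakharov [1] found numerically that weak noise leads to a statistically stationary state, called *integrable turbulence*, whose kurtosis $\langle|q|^4\rangle/\langle|q|^2\rangle^2$ equals 2. Gelash et al. [16] modeled this state by a gas of motionless solitons with the Weyl density of states, and Congy et al. [12] derived the value 2 from the kinetic theory of that gas. In the experiment [19], amplified noise was seen to destroy the wedge.

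We prove that *the second description is the correct one for almost every localized perturbation as well*, including arbitrarily small perturbations in the Schwartz class. The conclusions hold for individual solutions, with no ensemble average and no weak-noise limit.

## 2. Overview of Results

**Definitions and notation.**

- We write $\langle x\rangle=(1+x^2)^{1/2}$, and $[v,w]=v_1w_2-v_2w_1$ for the Wronskian.

- $\mathcal X$ is the affine Fréchet space of smooth $f$ with $\langle x\rangle^2\partial_x^j(f-q_\pm)\in L^2(\mathbb R_\pm)$ for all $j\ge0$. By [18, Theorem 4], every $f\in C_b^\infty$ has a unique global solution $q\in C^\infty(\mathbb R;C_b^\infty)$, depending continuously on $f$. A different proof of global existence, for $f\in L^\infty$ with $f'\in L^2$, is given in [2]. The usual weighted energy estimates for $q-f$ then show that the flow preserves $\mathcal X$.

- Let $B^+=i[0,1]$. The map $\lambda=(k^2+1)^{1/2}\sim k$ takes $\mathbb C^+\setminus B^+$ conformally onto $\mathbb C^+$. The two sides of $B^+$ correspond to $\lambda\in[-1,1]$. We set $u=\lambda-k$ and $d=1+u^2$. Note that $|u|\le1$ and that $ku$ is bounded.

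- For $\operatorname{Im}\lambda\ge0$, the Jost solutions of (1.2) are the columns $\psi_\pm=e^{\pm i\lambda(x-2kt)}\mu_\pm$ with $\mu_\pm\to e_\pm$ as $x\to\pm\infty$, where $e_+=(1,iu/q_+)^{\mathsf T}$ and $e_-=(iu/\bar q_-,1)^{\mathsf T}$. Their Wronskian $W(\lambda)=[\psi_+,\psi_-]$ is independent of $x$ and $t$.

- We compare $\psi_\pm$ with a different phase by setting
$$
M_\pm=e^{\mp i(\lambda x-2k^2t)}\psi_\pm,\qquad N(T)=1+\sup\big\{\log^+|M_\pm(x,t,\lambda)|:\ |x|,|t|\le T,\ \operatorname{Im}\lambda\ge0\big\}.
$$
The datum $f$ is called **turbulent** if $N(T)=o(T)$ as $T\to\infty$. Theorem 2.2 justifies the name.

**Random data.** Fix $\ell>0$ and a smooth function $\chi$ that is positive on $(0,\ell)$ and zero elsewhere, and put $\chi_y=\chi(\cdot-y)$. A random element $f$ of $\mathcal X$ has **subexponential noise** if, for every integer $y$,
$$
f=\tilde f_y+\zeta_y\chi_y,
$$
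where the conditional law of $\zeta_y\in\mathbb C$ given $\tilde f_y$ has a density bounded by a constant $\rho_y$, and $\log^+\rho_y=o(|y|)$.

Here are two examples, in which $f_0\in\mathcal X$ is arbitrary.

(a) $f=f_0+\sum_n r_n\zeta_n\chi_n$, where the $\zeta_n$ are independent and identically distributed with bounded density and finite variance, $r_n>0$, $\sum n^4r_n^2<\infty$ and $\log r_n=o(|n|)$.

(b) $f=f_0+w\,v$, where $w=\epsilon e^{-\langle x\rangle^\vartheta}$ with $\epsilon>0$, $0<\vartheta<1$, and $v$ is the stationary circular Gaussian field with spectral density $e^{-|\xi|^{1/2}}$. Indeed, if $\chi$ has Gevrey order $3/2$, then $\chi_y$ lies in the Cameron–Martin space of $wv$ with norm $O(1/w(y))$.

**Long-time asymptotic results.**

**Theorem 2.1 (Typical perturbations).** *A random datum with subexponential noise is almost surely turbulent.*

**Theorem 2.2 (The turbulent state).** *Let $f\in\mathcal X$ be turbulent. Then the solution of IVP (1.1) has the following properties.*

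*(i) For all $\xi_1<\xi_2$,*
$$
\lim_{t\to\infty}\frac1{(\xi_2-\xi_1)t}\int_{\xi_1t}^{\xi_2t}|q(x,t)|^2\,dx=1 .
$$

*(ii) Let $\mathcal R$ be any rectangle in the $xt$-plane, and let $\langle\cdot\rangle_T$ denote the average over its dilate $T\mathcal R$. As $T\to\infty$,*
$$
\langle|q|^2\rangle_T\to1,\qquad \langle\operatorname{Im}\bar qq_x\rangle_T\to0,\qquad \langle|q_x|^2\rangle_T\to1,\qquad \langle|q|^4\rangle_T\to2 .
$$

*(iii) Let $\Psi$ be a fundamental solution of (1.2), with $\operatorname{Im}\lambda\geq0$ and $W(\lambda)\neq0$. For any two points $(x_1,t_1)$ and $(x_2,t_2)$,*
$$
\lim_{T\to\infty}\frac1T\log\big\|\Psi(Tx_2,Tt_2)\Psi(Tx_1,Tt_1)^{-1}\big\|=\big|\operatorname{Im}\big[\lambda(x_2-x_1)-2k^2(t_2-t_1)\big]\big| .
$$

**Theorem 2.3 (Exponential decay).**

*(i) If $f\in\mathcal X$ and $e^{\kappa x}(f-q_+)\in L^1(\mathbb R_+)$ for some $\kappa>0$, then $f$ is not turbulent. The same holds for exponential decay on the left.*

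*(ii) For every $\epsilon>0$ there is a dense set of $f\in\mathcal X$, each tending to $q_\pm$ at some exponential rate together with all its derivatives, for which*
$$
\limsup_{t\to\infty}\ \sup_{|x|\le t}\ \frac1t\Big|\int_0^x\big(|q(s,t)|^2-1\big)\,ds\Big|\le\epsilon .
$$

**Remark 2.1 (Absence of the wedge).** According to [8], the intensity in the wedge is $(1+\alpha_{\rm im})^2-4\alpha_{\rm im}\operatorname{sn}^2(\cdot,m)$, where $\alpha_{\rm im}\to1$ and $m\to1$ as $x/t\to0$. Its mean therefore tends to $0$ at the center, which is incompatible with Theorem 2.2(i). The plane wave regions, where $|q|^4\to1$, are incompatible with Theorem 2.2(ii). Moreover, Theorem 2.3(ii) shows that the wedge asymptotics, understood locally uniformly in $x/t$, can fail if the rate in (1.3) is replaced by an arbitrary positive rate.

**Remark 2.2 (Almost every perturbation).** In example (a), take bounded $\zeta_n$ and $r_n=e^{-\sqrt{|n|}}$. The law of the noise then has compact support in the Schwartz space. Since $f_0$ is arbitrary, almost every Schwartz perturbation of the plane wave is turbulent, in the sense of prevalence [17].

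**Remark 2.3 (Soliton gas).** In Theorem 2.2(iii), the plane wave phase $\lambda(x-2kt)$ has been replaced by $\lambda x-2k^2t$. The Riesz measure of $\operatorname{Im}\lambda$ on $B^+$ is the Weyl distribution $s\,ds/(\pi\sqrt{1-s^2})$, $k=is$, while $k^2$ has no jump there. These are the density of states and the vanishing spectral flux of the gas proposed in [16].

**Structure of the paper.** Section 3 collects properties of the Jost solutions and outlines the argument. Section 4 contains the main estimate. Theorems 2.1, 2.2 and 2.3 are proved in Sections 5, 6 and 7, and Section 8 lists what remains open.

## 3. The Jost Solutions and Outline of the Asymptotic Analysis

Throughout, $\mathcal K$ denotes a compact subset of $\mathcal X$. We first recall standard facts about the direct problem [4, 8, 14].

Let $X_\pm$ and $Q_\pm$ be the limits of $X$ and $Q$ at $\pm\infty$. Then
$$
\mu_\pm(x)=e_\pm+\int_{\pm\infty}^xe^{(x-s)(X_\pm\mp i\lambda)}(Q-Q_\pm)(s)\,\mu_\pm(s)\,ds, \tag{3.1}
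$$
and the kernel is bounded by $C\langle x-s\rangle$ uniformly for $\operatorname{Im}\lambda\ge0$. Hence the $\mu_\pm$ are nonzero, bounded and continuous for $\operatorname{Im}\lambda\ge0$, and analytic for $\operatorname{Im}\lambda>0$. At $t=0$, uniformly in $\lambda$ and $f\in\mathcal K$,
$$
|\mu_\pm(x)|\le C\langle x\rangle,\qquad \mu_\pm(x)\to e_\pm\quad(x\to\pm\infty). \tag{3.2}
$$
The Wronskian $W$ is continuous in $(f,\lambda)$, and continuously differentiable for real $\lambda\ne0,\pm1$.

As $z=2ik\to\infty$ with $\operatorname{Im}k\ge0$, we have $\mu_{+,1},\mu_{-,2},W\to1$ and
$$
\frac{\psi_{+,2}}{\psi_{+,1}}=-\frac{\bar q}{z}+\frac{\bar q_x}{z^2}-\frac{\bar q_{xx}+|q|^2\bar q}{z^3}+O(z^{-4}),\qquad
\frac{\psi_{-,1}}{\psi_{-,2}}=-\frac qz-\frac{q_x}{z^2}+O(z^{-3}). \tag{3.3}
$$
At $t=0$ these expansions are uniform on $\mathcal K$. The first one follows from the Riccati equation $m_x=-\bar q-zm-qm^2$ by integration by parts. It uses only the behavior of the potential on a right half-line. On such a half-line its remainder, minus its limit at $+\infty$, is also $O(z^{-4})$ in $L^1$.

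Let $\Phi(x,t,k)$ solve $\Phi_t=Y\Phi$ with $\Phi(x,0,k)=I$. This matrix is entire in $k$, has determinant one, and is unitary for real $k$. Also $\|\Phi(\bar k)\|=\|\Phi(k)\|$. We have
$$
M_\pm=e^{\pm2ik^2t}\,\Phi(x,t,k)\,\mu_\pm(x,0)=e^{\mp2itku}\mu_\pm(x,t), \tag{3.4}
$$
and $|M_\pm|^2=|\psi_\pm|^2=d\le2$ for real $k$. The growth caused by the instability is measured by
$$
\Lambda(x,t)=\log\max_{k\in B^+}\|\Phi(x,t,k)\|\ge0 .
$$

For any potential, a solution of $\psi_x=X\psi$ satisfies $\partial_x|\psi|^2=2\operatorname{Im}k\,(|\psi_2|^2-|\psi_1|^2)$. Thus, for $\operatorname{Im}k\geq 0$,
$$
|e^{-ikx}\psi|\ \text{ is nondecreasing},\qquad |e^{ikx}\psi|\ \text{ is nonincreasing}. \tag{3.5}
$$
Since $|u|\le1$, it follows that for $x\le y$,
$$
|M_+(x,t)|\le e^{y-x}|M_+(y,t)|,\qquad |M_-(y,t)|\le e^{y-x}|M_-(x,t)|. \tag{3.6}
$$

Finally, the reflection $q(x,t)\mapsto q(-x,t)$ acts on solutions of (1.2) by $\psi\mapsto\sigma_1\overline{\psi(-x,t,-\bar k)}$. It interchanges $\psi_+$ and $\psi_-$, replaces $W(\lambda)$ by $\overline{W(-\bar\lambda)}$, and replaces $\Lambda(x,t)$ by $\Lambda(-x,t)$.

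**Lemma 3.1.** *For $f\in\mathcal K$ and all $(x,t)$, the following hold with $C=C(\mathcal K)$.*

*(a) $|M_\pm|\le C\langle x\rangle e^{\Lambda(x,t)}$ for $\operatorname{Im}\lambda\ge0$.*

*(b) $\log\|\Phi\|\le C\big(\Lambda(x,t)+|t|+\log(2+|x|)\big)|\operatorname{Im}k|$ for $|k|\le9$.*

*(c) If $|M_\pm(x,t,\cdot)|\le e^N$ with $N\ge1$, then $|q(x,t)|\le CN$ and $|q_x(x,t)|\le CN^2$.*

*Proof.* (a) For real $\lambda$, the number $k^2$ is real and $k\in\mathbb R\cup B^+$. The bound then follows from (3.2) and (3.4). It extends to the half-plane because $M_\pm$ is bounded and analytic.

(b) Fix $R\ge10$ such that $|W|\ge\frac12$ for $|k|\ge R$. Solve (3.4) for $\Phi$ and use (a). This gives $\log\|\Phi\|\le C(\Lambda+|t|+\log(2+|x|))$ on $|k|=R$. The subharmonic function $\log\|\Phi\|$ vanishes on $\mathbb R$, so (b) follows from the two-constants theorem in each half-disk.

(c) For real $k$, the vector $\psi_-^*=(\bar\psi_{-,2},-\bar\psi_{-,1})^{\mathsf T}$ solves (1.2) and is orthogonal to $\psi_-$. Hence $\psi_+=(W/d)\psi_-^*+b(k)\psi_-$. Applying (3.3) at $x=t=0$ gives $|b|\le C|k|^{-3}$. For $|k|>R$ define
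$$
\mathcal E(k)=\frac{M_{+,2}M_{-,2}}W(k)\quad(\operatorname{Im}k>0),\qquad
\mathcal E(k)=-\overline{\frac{M_{+,1}M_{-,1}}W(\bar k)}\quad(\operatorname{Im}k<0).
$$
Both boundary values on $\mathbb R$ equal $-\bar\psi_{-,1}\psi_{-,2}/d+O(|b|)$, so the jump of $\mathcal E$ is at most $C|k|^{-3}$. By (3.3), $\mathcal E=-\bar q/z+\bar q_x/z^2+O(z^{-3})$ in both half-planes.

The harmonic measure of $[-1,1]$ in the $\lambda$ half-plane is $O(1/|\lambda|)$. Therefore $|M_\pm|\le C$ and $|\mathcal E|\le C$ on the circle $|k|=N+R$. Cauchy's theorem for $\mathcal E$ and $k\mathcal E$ outside this circle gives (c). ∎

Next we complexify the amplitude of one bump. For $a=(a_1,a_2)\in\mathbb C^2$, let $g_a(k)$ be the matrix that carries $\psi(y+\ell)$ to $\psi(y)$ for the system
$$
\psi_x=\left[X|_{t=0}+\chi_y\begin{pmatrix}0&a_1+ia_2\\-a_1+ia_2&0\end{pmatrix}\right]\psi. \tag{3.7}
$$
It is entire in $(a,k)$ and locally bounded, uniformly in $y$ and $f\in\mathcal K$. For real $a$, (3.7) is the scattering problem for $f+\zeta\chi_y$ with $\zeta=a_1+ia_2$.

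For $\beta\ne0$ and $Z>0$, let $a(\beta,Z)$ be the point at which the constant matrix in (3.7) equals $Z(I-2P_\beta)$, where $P_\beta$ is the rank-one projection
$$
P_\beta=\frac12\begin{pmatrix}1&-1/\beta\\-\beta&1\end{pmatrix}.
$$

**Lemma 3.2.** *Let $\gamma=\exp\big(Z\int\chi-\int_y^{y+\ell}\operatorname{tr}(P_\beta Q)\,dx\big)$. As $Z\to\infty$, we have $\gamma^{-1}g_{a(\beta,Z)}(k)\to P_\beta$, uniformly in $y$, $f\in\mathcal K$ and $|k|\le3$.*

*Proof.* Put $\Pi(s,s')=P_\beta+\exp\big(-2Z\int_s^{s'}\chi_y\big)(I-P_\beta)$. Expanding in powers of $X$ gives
$$
e^{-Z\int\chi}g_{a(\beta,Z)}=\sum_{j\ge0}(-1)^j\int_{y<s_1<\dots<s_j<y+\ell}\Pi(y,s_1)X(s_1)\Pi(s_1,s_2)\cdots X(s_j)\Pi(s_j,y+\ell).
$$
Since $\chi>0$ on $(0,\ell)$, each factor $\Pi$ tends boundedly to $P_\beta$. The matrices $X$ are uniformly bounded, and $P_\beta XP_\beta=\operatorname{tr}(P_\beta Q)P_\beta$. Dominated convergence finishes the proof. ∎

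**Classical tools.** We use four known results.

- *Cartan's estimate* [20, Lecture 11]. Let $F$ be analytic with $|F|\le1$ in a disk. Suppose $\max|F|\ge e^{-n}$ on a smaller concentric disk of radius $r$. For $0<\tau<\frac12$, one has $|F|\ge\tau^{Cn}$ on the smaller disk, outside disks whose radii sum to at most $\tau r$. Here $C$ depends only on the ratio of the two radii.

- *Remez's inequality* [9, §5.1]. Let $p$ be a polynomial of degree at most $n$, and let $E\subset[0,1]$. Then $\max_{[0,1]}|p|\le(4/|E|)^n\sup_E|p|$. If $|E|=1-s\ge\frac12$, the factor may be replaced by $e^{Cn\sqrt s}$.

- *David's theorem* [13]. If a Jordan curve has length at most $Kr$ in every disk of radius $r$, then its Cauchy projections are bounded on $L^2$, with norm depending only on $K$.

- *The Lieb–Thirring inequality* [21]. For $V\geq0$, the negative eigenvalues $-E_j$ of $-\partial_x^2-V$ satisfy $\sum E_j^{3/2}\le\frac3{16}\int V^2$.

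**Overview of the analysis.** For the plane wave, $\Lambda(x,t)$ grows linearly in $t$. We show that a single bump at a distant point $y$ suppresses this growth at $x=y$, unless its amplitude lies in an exponentially small set. To do so we construct a determinant $\Delta(a)$ of size $O(y)$ with two properties:

1. Linear growth of $\Lambda$ forces $|\Delta(a)|\le e^{-cy^2}$.
2. At the complex amplitude of Lemma 3.2, the bump almost decouples the two half-lines, and $|\Delta|\ge e^{-Cy}$.

Cartan's estimate then shows that the first situation is rare. Trace formulae convert the bound on $\Lambda$ into bounds on the transport of mass, momentum and energy.

Several ideas are borrowed. Working with an entire fundamental solution near the cut is the idea of the robust inverse scattering transform [3]. The determinant is a finite-dimensional relative of the tau function [18, 22]. The use of Cartan's estimate to exclude small determinants comes from localization theory [10].

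## 4. The Effect of a Single Bump

Call $f$ **regular** if $W\ne0$ on $-2\le\lambda\le2$. Regular data form an open subset of $\mathcal X$.

**Proposition 4.1.** *Let $\mathcal K$ be a compact set of regular data, and let $0<\epsilon<1$. There are $c>0$ and $y_0$ such that, for all real $y\ge y_0$ and all $f\in\mathcal X$, the set*
$$
\Big\{\zeta\in\mathbb C:\ f+\zeta\chi_y\in\mathcal K,\ \ \max_{|t|\le y/\epsilon}\Lambda(y,t;f+\zeta\chi_y)>\epsilon y\Big\}
$$
*has Lebesgue measure at most $e^{-cy}$.*

The proof occupies this section. Constants may depend on $\mathcal K$, $\epsilon$ and $\chi$, and $y$ is large.

### 4.1. Reduction to a fixed time

If the set is nonempty, we may translate $\zeta$ and assume $f\in\mathcal K$. Elements of $\mathcal K$ tend to $q_+$ uniformly, so only $|\zeta|\le1$ can occur.

As long as $\Lambda(y,t)\le y$, Lemma 3.1(a) and (c) give $\|Y\|\le Cy^2$ on $B^+$. Thus $\Lambda(y,\cdot)$ has Lipschitz constant $Cy^2$ in this range. Since $\Lambda(y,0)=0$, each $\zeta$ in the set satisfies
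$$
f+\zeta\chi_y\in\mathcal K,\qquad \epsilon y/2\le\Lambda(y,t;f+\zeta\chi_y)\le\epsilon y \tag{4.1}
$$
for some $t\in y^{-3}\mathbb Z$ with $|t|\le y/\epsilon$. There are $O(y^4)$ such times. It therefore suffices to fix $t$ and bound the measure of the set (4.1).

### 4.2. The determinant

Let $\delta=A/y$, where the constant $A$ is chosen below. Let $U$ be the following thin neighborhood, within $\mathbb C^+$, of $B^+\cup(-\sqrt3,\sqrt3)$:
$$
U=\{k:\ |\operatorname{Re}\lambda|<2,\ 0<\operatorname{Im}\lambda<\delta\}\cup i(0,1].
$$
Its boundary is a Jordan curve in $|k|\le3$. It consists of the segment $[-\sqrt3,\sqrt3]$, two short sides on which $\operatorname{Re}\lambda=\pm2$, and the arc $\Gamma$ on which $\operatorname{Im}\lambda=\delta$.

Each piece lies on an algebraic curve of degree at most 4. By Crofton's formula, David's theorem applies uniformly in $\delta$. Hence the interior Cauchy projection $\mathcal C$ has norm at most an absolute constant $C_0\ge1$ on $L^2(\partial U)$. Since $|\operatorname{Im}k^2|=|\operatorname{Im}\lambda^2|\le4\delta$ on $\overline U$, we also have
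$$
|e^{\pm2ik^2t}|\le e^{8A/\epsilon}\quad\text{on }\overline U. \tag{4.2}
$$

On $[-2,2]$ we have $2-\sqrt3\le|u|\le1$. So the continuous functions
$$
\alpha_+=\tfrac12e^{i\lambda\ell}\Big(1-\frac{5iu}{q_+}\Big),\qquad \alpha_-=W\Big(1+\frac{iu}{5\bar q_+}\Big)
$$
do not vanish there. Choose polynomials $\nu_\pm(\lambda)$ with $|\nu_\pm\alpha_\pm-1|<1/(8C_0)$ on $[-2,2]$. By compactness, finitely many polynomials serve all $f\in\mathcal K$.

Here and below, $W$ and $\mu_\pm$ belong to the datum $f$ at time zero, so they do not depend on $a$. Define the $2\times2$ matrix
$$
S_a=\big(\nu_+e^{i\lambda\ell}g_a\,\mu_+(y+\ell),\ \ \nu_-d\,\mu_-(y)\big).
$$
For real $a$, its columns are $\nu_+$ and $\nu_-d$ times the functions $\mu_\pm(y)$ of the datum $f+\zeta\chi_y$.

To estimate the second column, let $\tilde e=(iu/\bar q_+,1)^{\mathsf T}$. Then $d\mu_-=b_1\tilde e+b_2e_+$, where $b_1=[e_+,\mu_-]$ and $b_2=[\mu_-,\tilde e]$ satisfy
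$$
b_1'=[e_+,(Q-Q_+)\mu_-],\qquad b_2'=2i\lambda b_2+[(Q-Q_+)\mu_-,\tilde e].
$$
By (3.2), the terms containing $Q-Q_+$ have $L^1(x,\infty)$ norm $O(\langle x\rangle^{-1/2})$ for $x\ge0$. So $b_1$ and $b_2$ are bounded on $\mathbb R_+$, and $b_1(+\infty)=W$. Integrating the second equation from $y/2$ to $y$, we obtain
$$
d\,\mu_-(y)=W\tilde e+O\big(e^{-y\operatorname{Im}\lambda}+y^{-1/2}\big). \tag{4.3}
$$
In particular, $S_a$ is bounded on $\Gamma$, locally uniformly in $a$.

For a row vector $F\in L^2(\partial U)^2$, set
$$
\mathcal L_aF=\Big(\mathcal C\big(\mathbf 1_\Gamma\,FS_ae^{2ik^2t\sigma_3}\big),\ \ F|_{\partial U\setminus\Gamma}\Big).
$$
This operator is entire in $a$. It is bounded uniformly in $y$ when $a$ ranges over a bounded set.

By Lemma 3.1(b), there is $C_1$ such that (4.1) implies
$$
\|\Phi(y,t,k;f+\zeta\chi_y)\|\le e^{C_1y|\operatorname{Im}k|},\qquad |k|\le9. \tag{4.4}
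$$
Let $D=\lceil(9C_1+3)y\rceil$. Let $\mathcal P\subset L^2(\partial U)^2$ be the $2D$-dimensional space of pairs of polynomials in $k$ of degree less than $D$. With $a^*=a(\frac15,Z)$, define
$$
\Delta(a)=\det\big((\mathcal L_{a^*}|_{\mathcal P})^*\,\mathcal L_a|_{\mathcal P}\big).
$$
This function is entire on $\mathbb C^2$. For every $R$,
$$
|\Delta(a)|\le e^{C_Ry},\qquad |a|\le R. \tag{4.5}
$$

### 4.3. A lower bound at a complex amplitude

Let $V=\begin{pmatrix}1&0\\-1/5&1\end{pmatrix}$, so that $V^{-1}P_{1/5}=\frac12\begin{pmatrix}1&-5\\0&0\end{pmatrix}$. Put
$$
S'=e^{-2ik^2t\sigma_3}\,V^{-1}S_{a^*}\operatorname{diag}(\gamma^{-1},1)\,e^{2ik^2t\sigma_3}.
$$
By (3.2), Lemma 3.2, (4.2) and (4.3), we have on $\Gamma$
$$
S'_{11}=\nu_+\alpha_++o_Z(1)+o_y(1),\qquad S'_{22}=\nu_-\alpha_-+O(e^{-A})+o_y(1),
$$
$$
|S'_{12}|\le Ce^{16A/\epsilon},\qquad |S'_{21}|\le e^{16A/\epsilon}o_Z(1).
$$
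Here $o_y(1)\to0$ as $y\to\infty$, and $o_Z(1)\to0$ as $Z\to\infty$ uniformly in $y$. We fix first $A$ and then $Z$ so that, for all large $y$,
$$
\sup_\Gamma|S'_{jj}-1|\le\frac1{2C_0}\quad(j=1,2),\qquad 8C_0^2\,\sup_\Gamma|S'_{12}|\,\sup_\Gamma|S'_{21}|\le1. \tag{4.6}
$$

For $F\in\mathcal P$, let $(F_1,F_2)=FVe^{2ik^2t\sigma_3}$. These functions are entire, so
$$
F_j=\mathcal C(\mathbf 1_\Gamma F_j)+\mathcal C(\mathbf 1_{\partial U\setminus\Gamma}F_j).
$$
The second term is controlled by $\|\mathcal L_{a^*}F\|$. So is $\mathcal C(\mathbf 1_\Gamma(F_1,F_2)S')$. Therefore
$$
\|F_1\|\le C\|\mathcal L_{a^*}F\|+\tfrac12\|F_1\|+C_0\sup|S'_{21}|\,\|F_2\|,
$$
$$
\|F_2\|\le C\|\mathcal L_{a^*}F\|+\tfrac12\|F_2\|+C_0\sup|S'_{12}|\,\|F_1\|.
$$
By (4.6) and (4.2), $\|F\|\le C\|\mathcal L_{a^*}F\|$. Hence
$$
\Delta(a^*)\ge e^{-Cy}. \tag{4.7}
$$

### 4.4. Growth makes the determinant small

Let $a$ be real and let $\zeta=a_1+ia_2$ satisfy (4.1). In this subsection $\Phi$, $\Lambda$ and $M_\pm$ belong to $f+\zeta\chi_y$ and are evaluated at $(y,t)$.

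Choose an entry $\phi_0$ of $\Phi$ with $\max_{B^+}|\phi_0|\ge e^\Lambda/2$, and let $\phi$ be the row containing it. Fix an integer $n_0\ge2+\deg\nu_\pm$. For a polynomial $p$ of degree less than $n\le y$, put
$$
h(k)=\frac{p(\omega)}{(k+10i)^{n_0}},\qquad \omega=\frac{k-10i}{k+10i},\qquad \|p\|=\max_{|\omega|\le1}|p(\omega)|.
$$
Let $F_p\in\mathcal P$ be the Taylor polynomial of $h\phi$ at $k=0$. On $|k|\le9$ we have $|\omega|\le19$, and $3^{-D}19^ne^{9C_1y}\le1$. So (4.4) gives
$$
|F_p-h\phi|\le C\|p\|,\qquad |k|\le3. \tag{4.8}
$$

*The vector $\mathcal L_aF_p$ is small.* By (3.4), the entries of $G=h\phi S_ae^{2ik^2t\sigma_3}$ are $h\nu_+$ and $h\nu_-d$ times components of $M_+$ and $M_-$. Thus $G$ is analytic in $\mathbb C^+\setminus\overline U$, continuous up to the boundary, and $O(k^{-2})$ at infinity.

By Cauchy's theorem, its Cauchy integral over $\Gamma$ equals, inside $U$ and up to sign, its Cauchy integral over the two short sides and the real half-lines $|k|\ge\sqrt3$. On these curves $\Phi$ is bounded, by unitarity and (4.4). By (3.2) and (4.2), $|G|\le Cy\|p\|\langle k\rangle^{-2}$ there.

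The contribution of the short sides is controlled by the norm of $\mathcal C$. The half-lines contribute a function in $H^2(\mathbb C^+)$, and arc length on $\partial U$ is a Carleson measure with a uniform constant. Together with (4.8), this gives
$$
\|\mathcal L_aF_p\|\le Cy\|p\|. \tag{4.9}
$$

*The vector $F_p$ is large.* As in (4.8), $\phi_0$ differs on $B^+$ by $O(1)$ from a polynomial of degree less than $D$. Since $\Lambda\ge\epsilon y/2$ and $D=O(y)$, Remez's inequality shows that $|\phi_0|\ge e^{\Lambda/2}$ on a subset of $B^+$ of measure at least $2s$, where $s>0$ is independent of $y$. Remove $i[0,s]$ from this subset and call the rest $E$.

If $k\in B^+$ and $k'\in\Gamma$, then $|k'^2-k^2|=|\lambda'-\lambda||\lambda'+\lambda|\ge\delta^2$. Hence $\operatorname{dist}(E,\partial U)\ge\delta^2/4$.

The map $\omega$ takes $B^+$ diffeomorphically onto a real interval. A second use of Remez's inequality therefore gives $\sup_E|p(\omega)|\ge(cs)^n\|p\|$. Take $n=\lfloor c_1y\rfloor$, with $c_1\in(0,1)$ so small that $(cs)^n\ge e^{-\epsilon y/16}$. Then $\sup_E|h\phi|\ge c\,e^{3\epsilon y/16}\|p\|$. By (4.8) and Cauchy's formula in $U$,
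$$
\|F_p\|\ge e^{\epsilon y/6}\|p\|. \tag{4.10}
$$

By (4.9) and (4.10), the vectors $F_p$ form an $n$-dimensional subspace of $\mathcal P$ on which $\mathcal L_a$ has norm at most $e^{-\epsilon y/8}$. Hadamard's inequality yields
$$
|\Delta(a)|\le C^{D}e^{-n\epsilon y/8}\le e^{-c_2y^2}. \tag{4.11}
$$

### 4.5. The measure estimate

Starting from (4.5) and (4.7), apply Cartan's estimate with a small fixed $\tau$, first in $a_1$ and then in $a_2$. This produces a real point $a^0\in[-1,1]^2$ with $|\Delta(a^0)|\ge e^{-Cy}$.

For each real unit vector $e$, apply Cartan's estimate to $r\mapsto\Delta(a^0+re)$, now with $\tau=e^{-c_3y}$ and $c_3$ small. The set of $r\in[0,3]$ on which (4.11) holds has measure at most $Ce^{-c_3y}$. Integration in polar coordinates shows that the set (4.1) has measure at most $Ce^{-c_3y}$. This proves Proposition 4.1. ∎

## 5. Typical Perturbations: Proof of Theorem 2.1

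Let $f$ have subexponential noise. For every Borel set $E\subset\mathcal X$ and every integer $y$,
$$
\mathbb P(f\in E)\le\rho_y\sup_{h\in\mathcal X}\big|\{\zeta:\ h+\zeta\chi_y\in E\}\big|. \tag{5.1}
$$

We also have $\mathbb P(f\in E)=0$ whenever all the sets $\{(\zeta,\zeta'):h+\zeta\chi_y+\zeta'\chi_{y+1}\in E\}$ are null. To see this, let $E_1$ be the set of $h$ for which the section of $E$ in the direction $\chi_y$ has positive measure. By Fubini's theorem, $E_1$ has null sections in the direction $\chi_{y+1}$. The set $E\setminus E_1$ has null sections in the direction $\chi_y$. Now apply (5.1) to both sets.

**Lemma 5.1.** *Almost surely, $f$ is regular.*

*Proof.* First fix $\lambda\in[-2,2]$ and $h\in\mathcal X$. The function $\zeta\mapsto W(\lambda;h+\zeta\chi)$ is the restriction to real $a$ of the entire function $[e^{i\lambda\ell}g_a\mu_+(\ell),\mu_-(0)]$. We have $[P_\beta\mu_+(\ell),\mu_-(0)]\ne0$ for all but at most two values of $\beta$. By Lemma 3.2, this entire function is not identically zero. So (5.1) gives $\mathbb P(W(\lambda)=0)=0$ for each fixed $\lambda$.

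We may therefore discard the finitely many $\lambda\in[-2,2]$ at which $\lambda=\pm1$, or $e^{2i\lambda}$ is real, or $\hat\chi(\lambda):=\int\chi e^{2i\lambda x}dx$ vanishes.

Let $\lambda_0$ be any remaining point, and suppose $W(\lambda_0;h)=0$. Then $\psi_-=b\psi_+$ with $b\ne0$. The derivative of $W$ in the direction $\zeta\chi_y$ is
$$
-b\int\chi_y\big(\bar\zeta\psi_{+,1}^2+\zeta\psi_{+,2}^2\big)dx=-b\,e^{2i\lambda_0y}\Big[\hat\chi(\lambda_0)\Big(\bar\zeta-\zeta\frac{u^2}{q_+^2}\Big)+o(1)\Big],\qquad y\to+\infty .
$$
Choose $\zeta$ so that the main term is nonzero. For large $y$, the derivatives in the directions $\zeta\chi_y$ and $\zeta\chi_{y+1}$ are then linearly independent over $\mathbb R$. This remains true on a neighborhood $\mathcal N\times\mathcal I$ of $(h,\lambda_0)$, where $\mathcal I$ is a compact interval.

For any $h'$, the map $(\zeta,\zeta',\lambda)\mapsto W(\lambda;h'+\zeta\chi_y+\zeta'\chi_{y+1})$ is thus a $C^1$ submersion from $\mathbb R^5$ to $\mathbb R^2$ wherever its argument lies in this neighborhood. Its zero set there is three-dimensional, so it projects to a null set in $(\zeta,\zeta')$. Hence the event that $f\in\mathcal N$ and $W$ vanishes somewhere on $\mathcal I$ has probability zero. Countably many such neighborhoods cover all pairs $(h,\lambda_0)$. ∎

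By Lemma 5.1 and tightness, there are compact sets $\mathcal K$ of regular data with $\mathbb P(f\in\mathcal K)$ arbitrarily close to one. Fix such a set and $\epsilon\in(0,1)$.

Apply Proposition 4.1 to $\mathcal K$, and also to its reflection with the bump $\chi(\ell-\cdot)$. Since $\sum_y\rho_ye^{-c|y|}<\infty$, (5.1) and the Borel–Cantelli lemma show that, almost surely on $\{f\in\mathcal K\}$,
$$
\Lambda(y,t)\le\epsilon|y|\quad\text{for }|t|\le|y|/\epsilon
$$
at all but finitely many points $y$ of $\mathcal Y=\mathbb N\cup(\ell-\mathbb N)$.

Let $T$ be large and $|x|,|t|\le T$. There are $y_1\le x\le y_2$ in $\mathcal Y$ with $\epsilon T\le|y_j|\le T+1$ and $|y_j-x|\le2\epsilon T+1$. Lemma 3.1(a) at these two points, followed by (3.6), gives
$$
N(T)\le3\epsilon T+O(\log T). \tag{5.2}
$$
Letting $\epsilon\to0$ and $\mathbb P(f\in\mathcal K)\to1$ along sequences proves Theorem 2.1. ∎

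## 6. The Turbulent State: Proof of Theorem 2.2

Part (iii) is immediate. We may take $\Psi=(M_+,M_-)e^{i(\lambda x-2k^2t)\sigma_3}$. The first factor has determinant $W\neq0$, so both it and its inverse are of size $e^{o(T)}$.

For the other parts, fix a smooth nondecreasing function $\eta$ with $\eta(s)=0$ for $s\le-1$ and $\eta(s)^2+\eta(-s)^2=1$. Define the renormalized mass, momentum and energy to the right of $x$ by
$$
\begin{aligned}
H_0(x,t)&=\int\eta(s-x)^2\,(|q|^2-1)\,ds,\\
H_1(x,t)&=\int\eta(s-x)^2\operatorname{Im}(\bar qq_s)\,ds-t,\\
H_2(x,t)&=\int\eta(s-x)^2\,(|q_s|^2-|q|^4+1)\,ds .
\end{aligned}
$$
Let $H_j^-(x,t)$ be the same quantities for the reflected solution, evaluated at $(-x,t)$. Then $H_0+H_0^-$ and $H_2+H_2^-$ are the total renormalized mass and energy, which are constant.

In this section $N=N(2T)$, and constants may depend on $f$.

### 6.1. Trace formulae and the transport of mass

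Let $|x|\le2T-1$ and $|t|\le T$. Put $p(s)=\eta(s-x)q(s,t)$. Let $\phi$ be the solution of the scattering problem with potential $p$ that equals $e^{-ik(s-x)}(0,1)^{\mathsf T}$ for $s\le x-1$. For $|k|\ge2$ and $\operatorname{Im}k\ge0$, define
$$
G=d^{-1/2}e^{-i\lambda x+2ik^2t+it}\,[\psi_+,\phi]\big|_{s\ge x+1}.
$$
By (3.5), $|\phi(x+1)|\le e^{\operatorname{Im}k}$, and so $|G|\le|d|^{-1/2}e^{-\operatorname{Im}u}|M_+(x+1,t)|$. Thus $|G|\le e^{N+1}$ everywhere, and $|G|\le1$ for real $k$.

Continue $\psi_+$ to $s<x+1$ as a solution with potential $p$, and let $m$ be the ratio of its second component to its first. The logarithmic derivative of the first component is $ik+pm$. For large $k$, therefore,
$$
\log G=-\tfrac12\log d+it(1-2ku)-\int\big(pm-iu\mathbf 1_{s>x}\big)\,ds .
$$
Insert (3.3) for the potential $p$, together with $u=\frac1{2k}-\frac1{8k^3}+O(k^{-5})$. Since $\operatorname{Re}\int p\bar p_s=\frac12$, we find
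$$
\log G=-i\Big(\frac{H_0}{2k}+\frac{H_1}{4k^2}+\frac{\widetilde H_2}{8k^3}\Big)+O(k^{-4}),
$$
where
$$
\widetilde H_2=\int\big(|p_s|^2-|p|^4+\mathbf 1_{s>x}\big)ds=H_2+O\Big(1+\int_{x-1}^{x+1}|q|^4ds\Big).
$$

The variable $w=k+4/k$ maps the domain of $G$ onto the upper half-plane. By the maximum principle,
$$
\widetilde G(w)=G\cdot\Big(\frac{w-4}{w+4}\Big)^{i(N+1)/\pi}
$$
satisfies $|\widetilde G|\le\min(1,|G|)$ there. Moreover, $\log\widetilde G=-i\sum_{j=0}^2s_jw^{-j-1}+O(w^{-4})$, with real coefficients
$$
s_0=\tfrac12H_0+\tfrac8\pi(N+1),\qquad s_1=\tfrac14H_1,\qquad s_2=\tfrac18\widetilde H_2+2H_0+O(N). \tag{6.1}
$$

The canonical factorization of $\widetilde G$ reads
$$
\widetilde G(w)=\prod_l\frac{w-w_l}{w-\bar w_l}\,\exp\Big(-i\int_{\mathbb R}\frac{d\sigma(\xi)}{w-\xi}\Big),\qquad \sigma\ge0 .
$$
By the expansion at infinity, the zeros $w_l$ lie in a bounded set, and $\sigma$ has density $O(\xi^{-4})$ for large $|\xi|$. Comparing coefficients gives the trace formulae
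$$
s_j=\int\xi^j\,d\sigma+\frac2{j+1}\sum_l\operatorname{Im}w_l^{\,j+1},\qquad j=0,1,2. \tag{6.2}
$$

In particular $s_0\ge0$, which bounds $H_0$ from below. The same bound for $H_0^-$, together with conservation of mass, bounds $H_0$ from above. Hence, for every $f\in\mathcal X$,
$$
|H_0|\le\tfrac{16}\pi N+C,\qquad s_0\le CN. \tag{6.3}
$$
Since $|q|^2\ge0$, sharp cutoffs can be compared with smooth ones. For $|x_1|,|x_2|,|t|\le T$ this gives
$$
\Big|\int_{x_1}^{x_2}(|q|^2-1)\,dx\Big|\le\tfrac{32}\pi N(2T)+C. \tag{6.4}
$$
This proves part (i).

We shall also use the following consequence of the factorization. For every $r>0$,
$$
\int_{\mathbb R}-\log|\widetilde G(\xi+ir)|\,d\xi=\pi\sigma(\mathbb R)+2\pi\sum_l\min(r,\operatorname{Im}w_l)\le\pi s_0 . \tag{6.5}
$$

### 6.2. The transport of momentum and energy

The only negative terms in the formula for $s_2$ come from zeros in the sector $\mathcal S=\{|\operatorname{Re}w|\le0.55|w|\}$. Indeed, outside $\mathcal S$ we have $\operatorname{Im}w^3\ge\frac15|w|^2\operatorname{Im}w$. We show that the zeros in $\mathcal S$ are controlled by the solution in a window of length $O(N)$.

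**Lemma 6.1.** *Let $f$ be turbulent. There is $C_2$ such that the following holds with $L=C_2N$. For large $T$ and $|x|,|t|\le T$,*
$$
|H_1|+|H_2|\le CJ,\qquad\text{where}\quad J(x,t)=N+\int_{|s-x|\le L+1}|q(s,t)|^4\,ds .
$$

*Proof.* Let $x'=x+L$. Since $N=o(T)$, we have $x'\le2T-1$ for large $T$. Let $\phi^-$ be the solution with potential $\eta(x'-s)q$ that equals $e^{ik(s-x')}(1,0)^{\mathsf T}$ for $s\ge x'+1$. Put
$$
G^-=d^{-1/2}e^{i\lambda x'-2ik^2t-it}\,[\phi^-,\psi_-]\big|_{s\le x'-1}.
$$
This is the mirror image of $G$ at the point $x'$. It has a companion $\widetilde G^-$ that obeys the same estimates as $\widetilde G$.

*Step 1: comparison with the window.* On $[x+1,x'-1]$, the four functions $\phi$, $\phi^-$, $\psi_\pm$ solve the same equation, and
$$
W[\phi^-,\phi]=[\psi_+,\phi][\phi^-,\psi_-]-[\phi^-,\psi_+][\psi_-,\phi].
$$
Evaluate the last two Wronskians at $x'-1$ and $x+1$, respectively. Their product is at most $\exp\big(2N+2\operatorname{Im}k-(L-2)\operatorname{Im}\lambda\big)$ in modulus. We have $\operatorname{Im}\lambda\ge\operatorname{Im}k-1$. So for $\operatorname{Im}k\ge2$ and $L\ge4$,
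$$
\big|d^{-1}e^{i\lambda L}W[\phi^-,\phi]-GG^-\big|\le Ce^{2N-L}. \tag{6.6}
$$

Let $r=r_0(1.01)^j$ for $j\geq0$, with $r_0$ large and fixed. The disks $|w-ir|\le0.6r$ cover the part of $\mathcal S$ in $\mathbb C^+$ outside a bounded set. The larger disks $|w-ir|\le0.65r$ have bounded overlap. On them $\operatorname{Im}k\ge2$, $W\ne0$ and $-\operatorname{Re}k^2\ge cr^2$.

By (6.3) and (6.5), each smaller disk contains a point where $|\widetilde G\widetilde G^-|\ge e^{-CN}$. Cartan's estimate in $|w-ir|<r$ then provides a circle centered at $ir$, with radius between $0.6r$ and $0.65r$, on which
$$
|GG^-|\ge|\widetilde G\widetilde G^-|\ge e^{-C_3N}.
$$
The constant $C_3$ is independent of $r$ and $C_2$. Fix $C_2$ so large that the right side of (6.6) is less than $e^{-C_3N}$. By Rouché's theorem, $[\phi^-,\phi]$ has at least as many zeros inside this circle as $G$ does. Summing over $r$, and using $s_0\le CN$ for the bounded part of $\mathcal S$, we obtain
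$$
\sum_{w_l\in\mathcal S}|w_l|^3\le CN+C\sum_j(\operatorname{Re}k_j^2)_-^{3/2}, \tag{6.7}
$$
where the $k_j$ are the zeros of $[\phi^-,\phi]$ in $\mathbb C^+$.

*Step 2: eigenvalues of the window.* Let $\tilde p=\eta(s-x)\eta(x'-s)q$, and let $\widetilde Q$ be the corresponding potential matrix. The $k_j$ are eigenvalues of $\mathcal D=-i\sigma_3(\partial_s-\widetilde Q)$, and a multiple zero gives a Jordan chain of the same length.

We follow the argument of [15]. The operator $\mathcal D$ is the sum of the self-adjoint operator $-i\sigma_3\partial_s$ and the skew-adjoint operator $i\sigma_3\widetilde Q$. Hence the real part of $\mathcal D^2$ is $-\partial_s^2-|\tilde p|^2$, acting on each of the two components.

For any finite collection of the $k_j$, Schur triangularization provides orthonormal vectors $v_j$ with $\langle\mathcal D^2v_j,v_j\rangle=k_j^2$. Jensen's inequality and the Lieb–Thirring inequality give
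$$
\sum_j(\operatorname{Re}k_j^2)_-^{3/2}\le\tfrac38\int|\tilde p|^4\,ds .
$$
So the left side of (6.7) is at most $CJ$.

*Step 3: conclusion.* By (6.2) and Step 2,
$$
0\le\Sigma:=\int\xi^2\,d\sigma+\sum_l|w_l|^2\operatorname{Im}w_l\le\tfrac{15}2s_2+CJ .
$$
With (6.1) and (6.3), this gives $H_2\ge-CJ$. By reflection $H_2^-\ge-CJ$, and conservation of energy gives $|H_2|\le CJ$. It follows that $\Sigma\le CJ$. Finally, (6.2) gives $|s_1|\le s_0+\Sigma$, so $|H_1|\le CJ$. ∎

### 6.3. The averages

Let $\mathsf A$ denote convolution in $x$ with the even probability density $(\eta^2)'$. The definitions of the $H_j$ and the local conservation of momentum give
$$
\partial_xH_0=1-\mathsf A|q|^2,\qquad \partial_xH_1=-\mathsf A\operatorname{Im}\bar qq_x,\qquad \partial_xH_2=-1-\mathsf A\big(|q_x|^2-|q|^4\big), \tag{6.8}
$$
$$
\partial_tH_1=\mathsf A\big(2|q_x|^2-|q|^4-\tfrac12\partial_x^2|q|^2\big).
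$$
In the last identity, the term $-t$ in $H_1$ cancels the contribution of the momentum flux at $+\infty$. As in [12], we combine the momentum flux with the energy density:
$$
\mathsf A|q|^4-2=\partial_tH_1+2\partial_xH_2-\tfrac12\partial_x^3H_0. \tag{6.9}
$$

Put $K(T)=T^{-2}\iint_{|x|,|t|\le T}|q|^4$. For fixed $R$, apply (6.3) and Lemma 6.1 with $RT$ in place of $T$. Since $N$ and $L$ are $o(T)$,
$$
T^{-3}\iint_{|x|,|t|\le RT}\big(|H_0|+|H_1|+|H_2|\big)\le o(1)\big(1+K(2RT)\big). \tag{6.10}
$$

Test (6.9) against $T^{-2}\varphi(x/T,t/T)$, where $\varphi\ge0$ is smooth, is supported in $[-3,3]^2$, and equals one on $[-2,2]^2$. By (6.10), for all large $T$,
$$
K(T)\le C+6^{-5}K(6T).
$$
Lemma 3.1(c) gives $K(T)\le CT^4$. Iterating along $T,6T,36T,\dots$ therefore shows that $K$ is bounded.

The right side of (6.10) now tends to zero for every $R$. By (6.8) and (6.9), the functions $|q|^2$, $\operatorname{Im}\bar qq_x$, $|q_x|^2$ and $|q|^4$, smoothed by $\mathsf A$ and evaluated at $(Tx,Tt)$, converge as distributions to $1$, $0$, $1$ and $2$.

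Three of these functions are nonnegative, and the remaining one becomes nonnegative after $|q|^2+|q_x|^2$ is added. Moreover, $\mathsf A$ acts on the scale $1/T$ in the rescaled variables. Approximating $\mathbf 1_{\mathcal R}$ from above and below by test functions proves part (ii). ∎

## 7. Exponential Decay: Proof of Theorem 2.3

**Part (i).** The bounded analytic function $W$ is not identically zero. So we can choose $\lambda_0\in(-1,0)$ with $W(\lambda_0)W(-\lambda_0)\ne0$. Near $\pm\lambda_0$, the function $k=i\sqrt{1-\lambda^2}$ is analytic and even.

By exponential decay, (3.1) continues $\psi_+(0,0,\lambda)$ analytically to a small disk about $\lambda_0$. The fundamental solution of (1.2) normalized at the origin is entire in $k$. Hence $\psi_+(T,T,\lambda)$ continues to the same disk.

Write $\lambda=\lambda_1+i\lambda_2$. For $\lambda_2\ge0$, the definition of $N(T)$ gives
$$
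\log|\psi_+(T,T,\lambda)|\le-\lambda_2\big(1+4|\lambda_1|\big)T+N(T).
$$
For $\lambda_2<0$, the continued solution is a linear combination of $\psi_\pm(T,T,-\lambda)$, with bounded coefficients independent of $T$. Hence
$$
\log|\psi_+(T,T,\lambda)|\le|\lambda_2|\,\big|1-4|\lambda_1|\big|\,T+N(T)+C .
$$

Average these bounds over a circle centered at $\lambda_0$. Since $\big|1-4|\lambda_1|\big|<1+4|\lambda_1|$, subharmonicity gives
$$
\log|\psi_+(T,T,\lambda_0)|\le-cT+N(T)+C .
$$
On the other hand, $|W(\lambda_0)|\le|\psi_+(T,T,\lambda_0)|\,e^{N(T)}$. Thus $2N(T)\ge cT-C$, and $f$ is not turbulent. Decay on the left is handled by reflection.

**Part (ii).** Regular data are open. They are also dense, by Lemma 5.1 applied to example (a) with small bounded noise. So regular data $f_0$ that equal $q_\pm$ outside a compact set are dense. Fix such an $f_0$. For small $r>0$, the set
$$
\mathcal K=\Big\{f_0+\sum_n\zeta_n\chi_n:\ |\zeta_n|\le re^{-\sqrt{|n|}}\Big\}
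$$
is compact, consists of regular data, and lies in any prescribed neighborhood of $f_0$.

We may assume $\epsilon<1$. Let $c$ be a constant from Proposition 4.1 that is valid for $\mathcal K$ and its reflection, with $\epsilon/100$ in place of $\epsilon$. Take the $\zeta_n$ independent and uniformly distributed on the disks of radii $re^{-\sqrt{|n|}-c|n|/4}$.

The resulting datum lies in $\mathcal K$ and decays exponentially with all its derivatives. Moreover, $\sum\rho_ne^{-c|n|}<\infty$. So the argument of Section 5 gives (5.2) almost surely, with $\epsilon/100$ in place of $\epsilon$. The conclusion follows from (6.4). ∎

## 8. Conclusions

The nonlinear stage of modulational instability is decided by the far tails of the perturbation. If the tails carry any randomness of subexponential size, the large-scale state is almost surely homogeneous with kurtosis 2, whatever the core of the perturbation and its discrete spectrum may be. By Proposition 4.1, any other outcome requires the tails to be tuned with exponential precision.

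Three questions are not answered here. First, we obtain the fourth moment as a space-time average, and we do not determine the full distribution of $|q|$. Second, for small exponential decay rates, Theorem 2.3 exhibits solutions that are not turbulent and do not follow the wedge; their limiting profiles, and the smallest rate that guarantees the wedge, remain to be found. Third, the proof uses integrability throughout, so it says nothing about the nonintegrable models of [6].
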